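\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lin}{span}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Column Number of Real Matrices with No Long Line Minor: an $O(m^2+m\ell)$ Bound via Scaling and Monotone Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a real matrix of rank $m$ whose column matroid has no $(\ell+2)$-point line as a minor has $O(m^2+m\ell)$ pairwise non-parallel columns. This is tight up to an absolute constant for all $m$ and $\ell$, and it is false over the complex numbers. Consequently, a real matrix with circuit imbalance $\kappa$ has $O(m^2+m\kappa)$ non-parallel columns, which is also tight. The conjectured bound $O(m^2+m\Delta)$ for $\Delta$-modular matrices follows as well, for a reason that involves neither integrality nor determinants.
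\end{abstract}

\section{Introduction}

This paper is about the size of real matrices that contain no long line. We answer the following question.
\begin{quote}
How many pairwise non-parallel columns can a real matrix of rank $m$ have, if its column matroid has no line with $\ell+2$ points as a minor?
\end{quote}

We first fix the terms. The word \emph{minor} is always used in the matroid sense. A minor of a set of vectors is obtained by projecting along the span of some of them and keeping some of the images. The line $U_{2,s}$ consists of $s$ pairwise non-parallel vectors in a plane. For $\ell,m\ge2$, let $g(\ell,m)$ be the maximum $n$ such that
\begin{itemize}
\item there is a matrix $A\in\RR^{m\times n}$ of rank $m$ with pairwise non-parallel columns,
\item the columns of $A$ have no $U_{2,\ell+2}$-minor.
\end{itemize}

The motivation comes from two parameters of linear and integer programming. An integer matrix of rank $m$ with $m$ rows is \emph{$\Delta$-modular} if the largest absolute value of an $m\times m$ subdeterminant equals $\Delta$, and \emph{$\Delta$-submodular} if it is at most $\Delta$. The \emph{generalized Heller constant} $h(\Delta,m)$ is the maximum number of distinct columns of a $\Delta$-modular matrix. The real counterpart of $\Delta$ is the \emph{circuit imbalance} $\kappa_A$. It is the largest ratio of the absolute values of two nonzero entries in a support-minimal nonzero vector of $\ker A$, and it equals $1$ if $\ker A=0$; see \cite{ENV}. A bound on either parameter excludes a long line.

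The study of $h$ starts with Heller's formula $h(1,m)=m^2+m+1$ \cite{Heller}. Lee et al.\ \cite{LPSX} obtained the bound $O(m^2\Delta^2)$, and Averkov and Schymura \cite{AS} obtained $O(m^4\Delta)$. Pribytkova, Gribanov, Taletskii and Moiseev \cite{PGTM} recently improved both by showing that
\[
h(\Delta,m)\le\Delta(m^2+m)+1\quad\text{for all sufficiently large }m .
\]
They also record the conjecture, attributed to \cite{LPSX,AS}, that
\begin{equation}\label{eq:conj}
h(\Delta,m)=\Theta(m^2+m\Delta).
\end{equation}
For $m\ge m_0(\Delta)$, Paat et al.\ \cite{PSWX} bound the number of non-parallel columns by $\binom{m+1}2+80\Delta^7m$.

Less is known when only a line is excluded. For arbitrary matroids, Kung \cite{Kung} proved the bound $(\ell^m-1)/(\ell-1)$. Geelen, Nelson and Walsh \cite{GNW} showed that over the complex numbers the exact maximum is
\begin{equation}\label{eq:complex}
(\ell-1)\binom m2+m
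\end{equation}
once $m$ is very large in terms of $\ell$. Over the reals, their structural results give $m^2+O_\ell(m)$, with a very large dependence on $\ell$. The first bound polynomial in both parameters is due to Dadush, Eisenbrand, Pinchasi, Rothvoss and Singer \cite{DEPRS}. They proved $O(m^4\ell)$ over the complex numbers and deduced the bound $O(m^4\kappa_A)$ for real matrices. Kroeker and Lund \cite{KL} have since studied matroid density through ordinary lines and point degrees, with applications to $\Delta$-submodular matrices.

The value \eqref{eq:complex} is attained by a Dowling geometry in every rank. Thus, no argument that is valid over the complex numbers can give a bound of order below $\ell m^2$. The real examples are much smaller:
\begin{equation}\label{eq:lower}
g(\ell,m)\ge\max\left\{\binom{m+1}2,\ (m-1)\ell+1\right\}.
\end{equation}
The first term comes from the complete graph. The second comes from $m-1$ concurrent lines, given by the vectors $e_1$ and $e_i+je_1$ for $2\le i\le m$ and $0\le j<\ell$.

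\subsection{Our Contribution}

We show that the lower bound \eqref{eq:lower} has the correct order for all values of the parameters.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that
\[
g(\ell,m)\le C\,(m^2+m\ell)\quad\text{for all }\ell,m\ge2 .
\]
\end{theorem}

Together with \eqref{eq:lower}, this gives
\[
\boxed{g(\ell,m)=\Theta(m^2+m\ell).}
\]
For $\ell\ge m$, the real answer is smaller than the complex one by a factor of order at least $m$. To our knowledge, no bound of order below $\ell m^2$ was known in this range.

The theorem also has a geometric reading. Among $n$ points affinely spanning $\RR^d$, $d\ge2$, some span a $(d-2)$-flat that lies in at least $cn/d-d-1$ spanned hyperplanes, where $c>0$ is absolute. This extends the weak Dirac theorem to all dimensions, with the optimal order of dependence on $d$.

\begin{corollary}\label{cor:kappa}
A real matrix $A$ of rank $m$ has $O(m^2+m\kappa_A)$ pairwise non-parallel columns.
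\end{corollary}

The two examples behind \eqref{eq:lower} show that this is tight as well. Conjecture \eqref{eq:conj} is a further consequence.

\begin{corollary}\label{cor:delta}
$h(\Delta,m)=O(m^2+m\Delta)$.
\end{corollary}

The constant $C$ produced by the proof is very large, and we do not determine the leading coefficients.

The proof starts from a minimal counterexample, which has many collinear triples. We use the scaling of Forster \cite{Forster} and Barthe \cite{Barthe} to find a set in which a constant fraction of the pairs span a line with a third point. The idea of locating clusters of triples in this way is due to Dvir, Saraf and Wigderson \cite{DSW}. We then show that, in a suitable minor, such a set splits into large classes modulo a subspace of bounded dimension. Finally, we contract a path through these classes, chosen so that the classes are laid end to end. This step combines a greedy long-path argument with the usual proof of $|A+B|\ge|A|+|B|-1$, and it is where the order of $\RR$ is essential.

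\section{Preliminaries}

\subsection{Notation}

A \emph{configuration} is a finite set of pairwise non-parallel nonzero vectors in a finite-dimensional real vector space. We call its elements \emph{points} and rescale them freely. To \emph{contract} some points is to pass to the quotient by their span, discard zero vectors, and identify parallel ones. A minor is a subset of a contraction.

Two points of a configuration are \emph{tied} if their span contains a third point of the configuration. If they remain distinct points after a contraction, then they remain tied.

Let $T$ be a subspace and let $S$ be a set of points outside $T$. The \emph{classes of $S$ modulo $T$} are the maximal subsets whose images in the quotient by $T$ are parallel. Classes are \emph{independent} if the corresponding directions in the quotient are linearly independent.

A finite family of vectors is \emph{$K$-sparse} if each subfamily $S$ satisfies $|S|\le K\rank S$. It is \emph{$K$-sparse modulo $T$} if this holds for its image in the quotient by $T$.

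\subsection{Preliminaries from Matroid Theory and Incidence Geometry}

By Edmonds' theorem \cite{Edmonds}, for an integer $K\ge1$ every $K$-sparse family is a union of $K$ disjoint independent subfamilies. We also need the principal partition of a family; see \cite{Fujishige}.

\begin{lemma}\label{lm:principal}
Let $U$ be a finite family of vectors. For an integer $K\ge1$, let $U_K$ be the largest subfamily that maximizes $f_K(S)=|S|-K\rank S$. Then $U=U_1\supseteq U_2\supseteq\cdots$, we have $\rank U_K\le|U|/K$, and $U\setminus U_K$ is $K$-sparse modulo $\lin U_K$.
\end{lemma}

\begin{proof}
The function $f_K$ is supermodular, so it has a largest maximizer. Since $f_1$ is monotone, $U_1=U$. The last two assertions restate $f_K(U_K)\ge0$ and $f_K(U_K\cup S)\le f_K(U_K)$. For $K<K'$, we have
\begin{align*}
f_K(U_K\cup U_{K'})-f_K(U_K)&\ge f_K(U_{K'})-f_K(U_K\cap U_{K'})\\
&\ge f_{K'}(U_{K'})-f_{K'}(U_K\cap U_{K'})\ge0 .
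\end{align*}
Hence $U_{K'}\subseteq U_K$.
\end{proof}

The \emph{level} of a nonzero vector $x\in U$ is the largest $K$ with $x\in U_K$.

The weak Dirac theorem of Beck \cite{Beck} and Szemer\'edi and Trotter \cite{ST} states that any $n$ non-collinear points of the real plane include one that lies on at least $c_0n$ of the lines they determine. Here $c_0\in(0,1)$ is absolute.

\begin{lemma}\label{lm:dirac}
A configuration of rank $r\ge2$ with $n$ points has a minor of rank two with at least $c_0^{\,r-2}n$ points.
\end{lemma}

\begin{proof}
If $r\ge3$, a generic linear map to $\RR^3$ preserves the ranks of all triples. So the contraction of some point leaves at least $c_0n$ points. Repeat this $r-2$ times.
\end{proof}

The next device is taken from Barak et al.\ \cite{BDWY}.

\begin{lemma}\label{lm:latin}
In every configuration, one can assign to each ordered tied pair $(x,y)$ a third point $z(x,y)$ of its span so that any two of $x$, $y$, $z(x,y)$ determine the remaining one.
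\end{lemma}

\begin{proof}
On each line with $s\ge3$ points, use an idempotent Latin square of order $s$. Such squares exist for all $s\ne2$.
\end{proof}

\subsection{Preliminaries on Scaling}

The following is a weak form of the Forster--Barthe theorem. We include its short proof.

\begin{lemma}\label{lm:forster}
Let $K\ge1$ be an integer and let $U$ be a $K$-sparse family. There is an inner product on $\lin U$ such that, after the members of $U$ are rescaled to unit length,
\[
\sum_{x\in U}\ip xu^2\le2K\quad\text{for every unit vector }u .
\]
\end{lemma}

\begin{proof}
Identify $\lin U$ with $\RR^r$. On the symmetric matrices $0\prec P\preceq I$, consider
\[
f(P)=\sum_{x\in U}\log(x^\top Px)-2K\log\det P .
\]
Split $U$ into $K$ independent subfamilies, and extend each to a basis by vectors of Euclidean length one. The added vectors $v$ satisfy $v^\top Pv\le1$. Hadamard's inequality for each basis therefore gives $f(P)\ge-K\log\det P-c$, with $c$ independent of $P$. So $f$ attains its minimum at some $P$.

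Put $\hat x=P^{1/2}x/\|P^{1/2}x\|$. For a unit vector $u$ and $0\le t<1$, the matrix $P^{1/2}(I-tuu^\top)P^{1/2}$ is admissible. The derivative of $f$ along this curve at $t=0$ equals $2K-\sum_x\ip{\hat x}u^2$, and it is nonnegative.
\end{proof}

In this inner product, the following holds for every $\theta>0$.
\begin{itemize}
\item[(S1)] For a unit vector $u$, at most $2K/\theta^2$ members $x\in U$ satisfy $|\ip xu|\ge\theta$. At most $4K/\theta^2$ members have a projection of length at least $\theta$ onto a given two-dimensional subspace.
\end{itemize}
We use two more facts, valid in any Euclidean space.
\begin{itemize}
\item[(S2)] Among three linearly dependent unit vectors, some two satisfy $|\ip xy|\ge1/2$.
\item[(S3)] If unit vectors $x_1,\dots,x_w,z$ satisfy $|\ip{x_i}z|\ge1/2$ for all $i$, then at least $w^2/8$ ordered pairs $(i,j)$ satisfy $|\ip{x_i}{x_j}|\ge1/8$.
\end{itemize}
For (S3), choose the signs so that $\ip{x_i}z\ge1/2$. Then $\sum_{i,j}\ip{x_i}{x_j}\ge w^2/4$, and each term is at most $1$.

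The last lemma of this section is a variant of the fractional Sylvester--Gallai theorems of \cite{BDWY}.

\begin{lemma}\label{lm:SG}
Let $U$ be a family of at most $n$ vectors, and let $\TC$ be a set of at least $\beta n^2$ ordered triples of its members, where $\beta>0$. Suppose that any two entries of a triple, with their positions, determine the triple. Suppose also that each entry lies in the span of the other two. Then a subspace of dimension at most $96/\beta$ contains at least half of the triples.
\end{lemma}

\begin{proof}
If $\beta n<96$, take $\lin U$. Otherwise, put $K=\lfloor\beta n/48\rfloor$ and $F=\lin U_K$, so that $\dim F\le96/\beta$. Apply Lemma~\ref{lm:forster} to the image of $U\setminus U_K$ modulo $F$.

A triple not contained in $F$ has at least two entries outside $F$, and their images are dependent. So two of its entries have normalized images with $|\ip xy|\ge1/2$. By (S1), there are at most $3n\cdot8K\le\beta n^2/2$ such triples.
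\end{proof}

\section{Proof of the Main Result (Theorem \ref{th:main})}

Let $N=2C(m+\ell)$, where $C$ is a large absolute integer constant. Suppose that a configuration of rank $m$ has no $U_{2,\ell+2}$-minor and has more than $Nm/2$ points. Among its minors $X$ with $|X|>\frac N2\rank X$, choose one with the fewest points. Then $|X|=\frac N2\rank X+1$, and every proper minor $Y$ of $X$ has at most $\frac N2\rank Y$ points. In particular,
\begin{equation}\label{eq:sparse}
\text{every minor of $X$ is $N$-sparse and has rank at most $m$.}
\end{equation}
The points that are not tied to a given point $x$ remain distinct when $x$ is contracted. There are thus at most $\frac N2(\rank X-1)$ of them, and
\begin{equation}\label{eq:ties}
\text{every point of $X$ is tied to at least $N/2$ points.}
\end{equation}

We will find a minor of bounded rank with $\Omega(N)$ points, which contradicts Lemma~\ref{lm:dirac}. The lemmas below have parameters $\gamma,\alpha,\eta,\eps\in(0,1)$. We always assume that $N/m$ is large in terms of these parameters. In the end they will be absolute constants.

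\begin{definition}
Let $Q$ be a subset of a minor $Y$ of $X$. Ties are taken in $Y$.
\begin{itemize}
\item $Q$ is \emph{$\gamma$-dense} if it contains at least $\gamma N^2$ tied pairs and $|Q|\le N/\gamma$.
\item $Q$ is \emph{$\gamma$-balanced} if it contains at least $\gamma N^2$ tied pairs and, for some integer $K\ge1$, it is $K$-sparse with $\rank Q\le N/(\gamma K)$.
\item An \emph{$(\alpha,\eta)$-gap of $Q$} consists of a subspace $F$ of dimension $d\ge1$ and a set $W\subseteq Q$ with $|W|\ge\alpha N$. It is required that $W$ is $(\eta N/d)$-sparse modulo $F$, and that each point of $W$ is tied to at least $\alpha N$ points of $Q\cap F$.
\end{itemize}
\end{definition}

Lemma~\ref{lm:dense} provides a dense set, and Lemma~\ref{lm:balanced} turns a balanced set into the required minor. Lemmas~\ref{lm:dichotomy}--\ref{lm:merge} lead from the former to the latter.

\subsection{A Dense Set and a Monotone Path}

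\begin{lemma}\label{lm:dense}
The configuration $X$ contains a $\frac1{576}$-dense set.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:forster} to $X$ with $K=N$. Call two points \emph{adjacent} if they are tied and $|\ip xy|\ge1/2$. By (S2), on a line with at least three points, at least a third of the pairs are adjacent. By \eqref{eq:ties}, the average degree of the adjacency graph is at least $N/6$.

By (S3) and convexity, there are at least $|X|N^2/288$ triples $(x,y,u)$ such that $y$ and $u$ are adjacent to $x$ and $|\ip yu|\ge1/8$. Some $u$ occurs as the last entry of at least $N^2/288$ of them. The set $Q=\{x\in X:|\ip xu|\ge1/8\}$ then contains at least $N^2/576$ tied pairs, and $|Q|\le128N$ by (S1).
\end{proof}

The next lemma merges many classes into one while keeping a fixed fraction of their points distinct.

\begin{lemma}\label{lm:path}
Let $Y$ be a configuration, $T$ a subspace, and $S\subseteq Y\setminus T$ a nonempty set. Suppose that each point of $S$ is tied to at least $\delta>0$ points of $S$. Then there are independent classes $S_1,\dots,S_s$ of $S$ modulo $T$, subsets $B_i\subseteq S_i$, and points $z_1,\dots,z_{s-1}\in Y$ with the following properties.
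\begin{enumerate}
\item[(i)] The subspace $T+\lin(S_1\cup\dots\cup S_s)$ contains at least $\delta/2$ points of $S$.
\item[(ii)] $|B_i|\ge\frac{\delta}{4|S|}|S_i|-1$ for every $i$.
\item[(iii)] Partition $\{1,\dots,s\}$ into intervals, and contract every $z_i$ for which $i$ and $i+1$ lie in the same interval. Then the points of $B_1\cup\dots\cup B_s$ remain distinct. The classes $S_i$ of each interval merge into one class modulo $T$, and these merged classes are independent.
\end{enumerate}
\end{lemma}

\begin{proof}
For each class choose a vector $b$, and scale its points to the form $b+t$ with $t\in T$. Choose a linear functional $\varphi$ on $T$ such that the \emph{heights} $H(b+t)=\varphi(t)$ are distinct within each class.

Put $\theta=\delta/(4|S|)<1/4$. Call a point of a class $S'$ \emph{central} if $S'$ has at least $\lfloor\theta|S'|\rfloor$ points of larger height and at least as many of smaller height. Every class has a central point, and at most $2\theta|S|=\delta/2$ points of $S$ are not central.

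Start with any class $S_1$, a central point $e_1\in S_1$, and $\sigma_1=1$. Suppose that a class $S_i$, a central point $e_i\in S_i$ and a real number $\sigma_i\ne0$ are given. Let $f_i$ maximize $\sigma_iH$ on $S_i$, and put
\[
B_i=\{x\in S_i:\sigma_iH(x)>\sigma_iH(e_i)\}.
\]
Since $e_i$ is central, (ii) holds. If $V_i=T+\lin(S_1\cup\dots\cup S_i)$ contains at least $\delta/2$ points of $S$, stop with $s=i$. Otherwise $f_i$ is tied to a central point $e_{i+1}\notin V_i$. Let $S_{i+1}$ be its class. Write a third point of their span as
\[
z_i=f_i-\lambda_ie_{i+1},\qquad\lambda_i\ne0,
\]
and put $\sigma_{i+1}=\sigma_i\lambda_i$. The dimension of $V_i$ grows at each step, so the process stops, and (i) holds.

Let $b_i$ be the vector chosen for $S_i$. Modulo $T$, the vectors $b_i$ are independent and $z_i\equiv b_i-\lambda_ib_{i+1}$. This proves the assertion about classes in (iii). It also shows that the $z_i$ are independent modulo $T$.

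Define two linear functionals on $V_s$. Let $\Phi$ extend $\varphi$ and vanish on all $z_i$. Let $\Psi$ vanish on $T$ and satisfy $\Psi(b_i)=1/\sigma_i$; it also vanishes on all $z_i$. For $x\in S_i$,
\[
\rho(x):=\frac{\Phi(x)}{\Psi(x)}=\sigma_i\Phi(b_i)+\sigma_iH(x).
\]
Thus $\rho(e_i)\le\rho(f_i)$, and $\rho$ maps $B_i$ injectively into the interval $(\rho(e_i),\rho(f_i)]$. Since $\Phi(z_i)=\Psi(z_i)=0$, we have $\rho(f_i)=\rho(e_{i+1})$. So these intervals are disjoint, and $\rho$ is injective on $B_1\cup\dots\cup B_s$. The ratio $\rho$ is unchanged by rescaling and by contracting any of the $z_i$. Hence these points remain distinct.
\end{proof}

\subsection{Balanced Sets}

\begin{lemma}\label{lm:balanced}
If a minor $Y$ of $X$ contains a $\gamma$-balanced set, then $X$ has a minor of rank $O(1)$ with $\Omega(N)$ points. The implied constants depend only on $\gamma$.
\end{lemma}

\begin{proof}
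Let $Q$ be the balanced set and $K$ its parameter. Then $\sqrt\gamma N\le|Q|\le N/\gamma$. Since $|Q|\le Km$, the number $K$ is large. If $N/K$ is bounded in terms of $\gamma$, then $Q$ itself is the required minor. So we may assume that $N/K$ is also as large as needed in terms of $\gamma$.

Apply Lemma~\ref{lm:forster} to $Q$, and scale all points of $Y\cap\lin Q$ to unit length. Call two points \emph{close} if the angle between the lines they span is at most $15^\circ$. By (S1), only $O(K)$ points of $Q$ are within $30^\circ$ of a given point.

\medskip\noindent\textbf{Step 1: quadruples.}
We construct a set $\RC$ of $\Omega(N^2K)$ quadruples $(x,y,x',y')\in Q^4$ with the following properties.
\begin{enumerate}
\item[(R1)] The points $x$ and $y$ are tied, $x'$ is close to $x$, and $y'$ is close to $y$.
\item[(R2)] Any three entries, with their positions, determine the fourth.
\item[(R3)] Each entry lies in the span of the other three.
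\end{enumerate}

Let $z(x,y)$ be as in Lemma~\ref{lm:latin}. By (S1), only $O(NK)$ pairs in $Q$ have $|\ip xy|\ge1/2$. By (S2), every other ordered tied pair has $|\ip x{z(x,y)}|\ge1/2$ or $|\ip y{z(x,y)}|\ge1/2$. After replacing $z(x,y)$ by $z(y,x)$ if necessary, $\Omega(N^2)$ ordered tied pairs satisfy the first inequality.

Let $w(z)$ count those among them with $z(x,y)=z$. By \eqref{eq:sparse}, at most $N\rank Q=O(N^2/K)$ points $z$ occur. Hence
\[
\sum_zw(z)^2=\Omega(N^2K),\qquad\sum_zw(z)=O(N^2).
\]
Pairs with the same $z$ have distinct first entries and distinct second entries. As $K$ is large, (S3) gives $\Omega(N^2K)$ quadruples with
\[
z(x,y)=z(x',y'),\qquad x\ne x',\qquad y\ne y',\qquad|\ip x{x'}|\ge1/8 .
\]
They satisfy (R2), and each spans a space of dimension at most three.

Discard a quadruple if $y$ or $y'$ has a projection of length at least $1/10$ onto $\lin(x,x')$. There are $O(NK)$ pairs $(x,x')$. By (S1) and (R2), we discard $O(NK^2)$ quadruples, a negligible fraction.

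A remaining quadruple spans a three-dimensional space. In that space, both $y$ and $y'$ are within the angle $\arcsin(1/10)$ of the line normal to $\lin(x,x')$. So $y$ and $y'$ are close, and there are only $O(NK)$ pairs $(y,y')$.

We can therefore repeat the deletion with the roles of $(x,x')$ and $(y,y')$ exchanged. Afterwards $x$ and $x'$ are close too. Any three entries of a surviving quadruple are independent, which gives (R3).

\medskip\noindent\textbf{Step 2: a subspace of bounded dimension.}
Call $x\in Q$ \emph{$c$-rich modulo $T$} if $x\in T$, or if the class of $x$ in $Q\setminus T$ has at least $cK$ points. A rich point stays rich when $T$ is enlarged.

\begin{claim}
For every $\beta>0$ there is $c=c(\beta,\gamma)>0$ with the following property. If $\RC'\subseteq\RC$ and $|\RC'|\ge\beta N^2K$, then there is a subspace of dimension at most $1/c$ modulo which at least $cN$ of the points occurring as first entries in $\RC'$ are $c$-rich. The same holds for second entries.
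\end{claim}

Properties (R1)--(R3) are symmetric, so it suffices to treat first entries. In the proof of the claim, constants may also depend on $\beta$.

There are $O(NK)$ pairs $(y,y')$. Delete from $\RC'$ all quadruples whose pair $(y,y')$ occurs fewer than $c_1N$ times. For a small constant $c_1>0$, at least half of $\RC'$ remains. Fix a point $y$ that is the second entry of $\Omega(NK)$ remaining quadruples, and let $\TC$ be the set of the corresponding triples $(x,x',y')$. Any two entries of such a triple determine it. Each $x$ is the first entry of $O(K)$ triples, and each $y'$ that occurs is the last entry of at least $c_1N$ triples.

By the Cauchy--Schwarz inequality, $\Omega(NK^2)$ ordered pairs of triples share their first entry. So some point $u$ is the middle entry of the second triple in $\Omega(K^2)$ of these pairs. The first triple and $u$ determine the second triple. Hence $\TC$ contains $\Omega(K^2)$ triples $(x,x',y')$ with $x$ close to $u$.

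All entries of these triples lie in the set $U$ of points of $Q$ within $30^\circ$ of $u$ or of $y$, and $|U|=O(K)$. By (R3), Lemma~\ref{lm:SG} applies to the image of $U$ modulo $y$. It yields a subspace $T\ni y$ of dimension $O(1)$ that contains $\Omega(K^2)$ of these triples. Each $y'$ is the last entry of at most $|U|$ of them, so $T$ contains $\Omega(K)$ distinct last entries.

It follows that $\Omega(NK)$ triples of $\TC$ have $y'\in T$. Therefore $\Omega(N)$ points $x$ are each the first entry of $\Omega(K)$ such triples, with distinct points $x'$. For each such triple, (R3) shows that $x$ and $x'$ either both lie in $T$ or belong to the same class modulo $T$. This proves the claim.

\smallskip
Now put $\beta=|\RC|/(4N^2K)=\Omega(1)$, take $c$ from the claim, and start with $T=0$. Suppose that a quarter of the quadruples have a first entry that is not $c$-rich modulo $T$, or that this holds for second entries. Apply the claim to these quadruples, and add the resulting subspace to $T$. At least $cN$ new points become rich, so this happens only $O(1)$ times.

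In the end $\dim T=O(1)$, and in at least half of the quadruples both $x$ and $y$ are rich. Each pair $(x,y)$ belongs to $O(K)$ quadruples, and $|Q\cap T|=O(K)$. So there are $\Omega(N^2)$ tied pairs among the rich points outside $T$. These points form $O(N/K)$ classes.

\medskip\noindent\textbf{Step 3: the path.}
From the rich points outside $T$, repeatedly delete a point tied to fewer than $c'N$ remaining points, or a class with fewer than $c'K$ remaining points. This destroys $O(c'N^2)$ tied pairs in total. For a small constant $c'>0$, a nonempty set $S$ is left.

Apply Lemma~\ref{lm:path} to $S$ with $\delta=c'N$. Since $Q$ is $K$-sparse, (i) gives $K(\dim T+s)\ge c'N/2$, so $s=\Omega(N/K)$. Since $K$ is large, (ii) gives $|B_i|=\Omega(K)$. After all the $z_i$ are contracted, $B_1\cup\dots\cup B_s$ consists of $\Omega(N)$ distinct points and has rank at most $\dim T+1$.
\end{proof}

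\subsection{From Dense Sets to Balanced Sets}

A dense set need not be balanced, because its points may lie at many different levels. Keeping only one range of levels would cost logarithmic factors. The next three lemmas avoid this loss. It is important that $\alpha$ in the first of them does not depend on $\eta$.

\begin{lemma}\label{lm:dichotomy}
Let $Q$ be a $\gamma$-dense set in a minor of $X$, and put $\alpha=\gamma^2/7$. For every $\eta$, either $Q$ has an $(\alpha,\eta)$-gap, or $Q$ contains a $\gamma'$-balanced set, where $\gamma'>0$ depends only on $\gamma$ and $\eta$.
\end{lemma}

\begin{proof}
Put $\Lambda=\lceil2/(\gamma\eta)\rceil$. Let the sets $Q_K$ and the levels be those of Lemma~\ref{lm:principal} for $Q$. The graph of ties on $Q$ has at least $\gamma^2N|Q|$ edges, so it has a subgraph of minimum degree at least $\gamma^2N$.

Let $W_0$ consist of $\lfloor\gamma^2N/2\rfloor$ vertices of this subgraph with the lowest levels, and let $K$ be the largest level in $W_0$. Each $w\in W_0$ has at least $\gamma^2N/2$ neighbours outside $W_0$ of level at least $K$. So $w$ has at least one of the following properties:
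\begin{enumerate}
\item[(a)] its level is at most $K/\Lambda$;
\item[(b)] it has at least $\gamma^2N/4$ neighbours of level at least $\Lambda K$;
\item[(c)] its level exceeds $K/\Lambda$, and it has at least $\gamma^2N/4$ neighbours outside $W_0$ with level in $[K,\Lambda K)$.
\end{enumerate}
One of these properties holds on a set $W\subseteq W_0$ with $|W|\ge|W_0|/3\ge\alpha N$.

\emph{Case (c).} Let $Q'$ be the set of points with level in $(K/\Lambda,\Lambda K)$. It contains at least $\alpha^2N^2$ tied pairs. By Lemma~\ref{lm:principal}, it is $\Lambda K$-sparse and has rank at most $\Lambda|Q|/K$. Hence it is $\gamma'$-balanced with $\gamma'=\min\{\alpha^2,\gamma/\Lambda^2\}$.

\emph{Cases (a) and (b).} Put $K'=K$ in case (a) and $K'=\Lambda K$ in case (b). Each point of $W$ has level at most $K'/\Lambda$ and is tied to at least $\alpha N$ points of $Q_{K'}$. Let $F=\lin Q_{K'}$ and $d=\dim F$, so that $1\le d\le|Q|/K'$.

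Put $K''=\lfloor K'/\Lambda\rfloor+1$. Levels are at least $1$, so $K''\le2K'/\Lambda\le K'$. The set $W$ is disjoint from $Q_{K''}$. It is therefore $K''$-sparse modulo $\lin Q_{K''}$, and so also modulo the smaller subspace $F$. Finally, $K''\le2N/(\Lambda\gamma d)\le\eta N/d$.
\end{proof}

A gap allows us to create almost all possible ties.

\begin{lemma}\label{lm:saturate}
Suppose that a set $Q$ in a minor $Y$ of $X$ has an $(\alpha,\alpha\eps)$-gap. Then some minor of $X$ contains a set $A$ with $\alpha N\le|A|\le|Q|$ in which every point is tied to all but at most $\eps N$ of the other points.
\end{lemma}

\begin{proof}
Let $(F,W)$ be the gap and $d=\dim F$. The rank of $W$ modulo $F$ is at least $d/\eps$. Choose $w_1,\dots,w_s\in W$ independent modulo $F$, with $s\ge d/\eps$. Let $A_j$ be the set of points of $Q\cap F$ tied to $w_j$ in $Y$.

We process $j=1,\dots,s$ in order. At step $j$ we contract one point of $(F+\RR w_j)\setminus F$. By independence, the earlier contractions are injective on $F+\RR w_j$, and all the contractions are injective on $F$. We identify $F$ with its image.

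If $A_j$ has the required property in the current minor, we are done. Otherwise some $a\in A_j$ is not tied to more than $\eps N$ other points $q\in A_j$. Contract a third point $w_j+\lambda a$ of $\lin(w_j,a)$. For each such $q$, a third point $w_j+\mu q$ of $\lin(w_j,q)$ becomes $\mu q-\lambda a$, where $\lambda,\mu\ne0$. The line through $a$ and $q$ had only two points, so this is a new point of $F$. Different points $q$ give different lines through $a$, and hence different new points.

Thus each step adds more than $\eps N$ points to $F$. If all $s$ steps were carried out, $F$ would contain more than $Nd$ points, contrary to \eqref{eq:sparse}.
\end{proof}

Once almost all ties are present, a second gap lets us assemble classes of nearly equal size.

\begin{lemma}\label{lm:merge}
Put $p=\lceil1/\alpha\rceil$ and $\eps=\alpha/(200p)$. Let $A$ be a set in a minor $Y$ of $X$ in which every point is tied to all but at most $\eps N$ of the other points. If $A$ has an $(\alpha,\eps)$-gap, then some minor of $X$ contains an $\eps^2$-balanced set.
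\end{lemma}

\begin{proof}
Let $(F,W)$ be the gap, $d=\dim F$, and $k=\eps N/d$. By shrinking $W$, we may assume that $\alpha N\le|W|\le N$. Let $k_1\ge k_2\ge\cdots$ be the sizes of the classes of $W$ modulo $F$, extended by zeros. Then $1\le k_1\le k$.

A point $w\in W$ is tied to at least $\alpha N$ points of $F$. The third points of these ties are distinct and lie in $(F+\RR w)\setminus F$. For different classes these sets are disjoint. So if $j$ classes have rank $r$ modulo $F$, then \eqref{eq:sparse} gives
\[
j\alpha N\le N(d+r).
\]
In particular, any $p(i+d)$ classes have rank at least $i$ modulo $F$.

Select independent classes greedily, in order of decreasing size, and let $S$ be their union. By the previous paragraph,
\[
|S|\ge\sum_{i\ge1}k_{p(i+d)}\ge\frac1p\sum_{j\ge p(d+1)}k_j\ge\frac{\alpha N-2pdk}p=198\,\eps N .
\]
Each point of $S$ is tied to at least $|S|/2$ points of $S$. Apply Lemma~\ref{lm:path} with $T=F$ and $\delta=|S|/2$. The classes of $S$ are independent, so (i) says that $\sum_i|S_i|\ge|S|/4$. As $s\le m\le\eps N$, property (ii) gives
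\[
\sum_i|B_i|\ge|S|/32-m\ge5\eps N .
\]

Each $|B_i|$ is at most $k$. Split $\{1,\dots,s\}$ into intervals on which $\sum|B_i|$ lies in $[k,2k)$, apart from a possible last interval on which the sum is below $k$. Contract as in (iii), and let $B$ be the union of the $B_i$ outside that exceptional interval. Then $4\eps N\le|B|\le N$.

The points of $B$ remain distinct, so all ties between them survive. Each is tied to at least $|B|-1-\eps N\ge2\eps N$ others, and $B$ contains at least $\eps^2N^2$ tied pairs.

Modulo $F$, the set $B$ consists of at most $N/k$ independent classes, each of size below $2k$. So $B$ is $K$-sparse for $K=\lceil2k\rceil\le3k$, and
\[
\rank B\le d+N/k\le2N/k\le6N/K .
\]
Hence $B$ is $\eps^2$-balanced.
\end{proof}

\medskip
\noindent\textbf{We now complete the proof of Theorem~\ref{th:main}.} Define the absolute constants
\[
\gamma_0=\frac1{576},\quad\alpha_0=\frac{\gamma_0^2}7,\quad\gamma_1=\frac{\alpha_0^2}4,\quad\alpha_1=\frac{\gamma_1^2}7,\quad\eps=\frac{\alpha_1}{200\lceil1/\alpha_1\rceil}.
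\]
By Lemma~\ref{lm:dense}, $X$ contains a $\gamma_0$-dense set $Q$. Apply Lemma~\ref{lm:dichotomy} to $Q$ with $\eta=\alpha_0\eps$. There are two outcomes.
\begin{itemize}
\item \textbf{$Q$ contains a balanced set.} Its parameter is an absolute constant.
\item \textbf{$Q$ has an $(\alpha_0,\alpha_0\eps)$-gap.} Lemma~\ref{lm:saturate} gives a set $A$ in a minor, with $\alpha_0N\le|A|\le N/\gamma_0$, in which every point is tied to all but at most $\eps N$ others. This set contains at least $\frac12|A|(|A|-1-\eps N)\ge\gamma_1N^2$ tied pairs, so it is $\gamma_1$-dense. Apply Lemma~\ref{lm:dichotomy} to $A$ with $\eta=\eps$. Either $A$ contains a balanced set, or $A$ has an $(\alpha_1,\eps)$-gap. In the latter case, Lemma~\ref{lm:merge} gives a balanced set in a further minor.
\end{itemize}
In every case, some minor of $X$ contains a $\gamma$-balanced set for an absolute constant $\gamma>0$. By Lemma~\ref{lm:balanced}, $X$ has a minor of rank $O(1)$ with $\Omega(N)$ points. By Lemma~\ref{lm:dirac}, it has a minor of rank two with at least $cN$ points, where $c>0$ is absolute.

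Choose $C$ so large that $N/m\ge2C$ meets the requirements of all the lemmas and $cN\ge\ell+2$. Then $X$ has a $U_{2,\ell+2}$-minor, a contradiction. Hence $g(\ell,m)\le Nm/2=C(m^2+m\ell)$. \qed

\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:kappa}]
Dadush et al.\ \cite{DEPRS} proved that the columns of a real matrix $A$ have no $U_{2,\ell+2}$-minor for some $\ell=O(\kappa_A)$. Apply Theorem~\ref{th:main}. The case $m=1$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delta}]
The columns of a $\Delta$-submodular matrix have no $U_{2,2\Delta+2}$-minor \cite[Proposition~8.6.1]{GNW}. By Theorem~\ref{th:main}, such a matrix of rank $r$ has $O(r^2+r\Delta)$ non-parallel columns.

To count distinct columns, we group them by the greatest common divisor of their entries, as in \cite[Lemma~5.3]{KL}. Let $A$ be $\Delta$-modular of rank $m$. Let $X_q$ be the set of its columns for which this divisor is $q$. Suppose that $X_q\ne\emptyset$, and let $r=\rank X_q$.

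Each basis of $X_q$ extends to a basis of the columns of $A$. It therefore generates a sublattice of index at most $\Delta$ in $\ZZ^m\cap\lin X_q$. In a basis of the latter lattice, the vectors of $\frac1qX_q$ form a $\lfloor\Delta/q^r\rfloor$-submodular matrix of rank $r$. They are primitive, so at most two of them are parallel to a given vector. Thus
\[
q^r\le\Delta,\qquad|X_q|=O\bigl(r^2+r\Delta/q^r\bigr).
\]
For $q=1$ this is $O(m^2+m\Delta)$. The sets $X_q$ of rank one have at most $2\Delta$ columns in total. For $q,r\ge2$ we have $r^2\le5q^{r-2}\le5\Delta/q^2$ and $r/q^r\le2/q^2$, so $|X_q|=O(\Delta/q^2)$. Summing over $q$ and adding the zero column completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} G.~Averkov and M.~Schymura. On the maximal number of columns of a $\Delta$-modular integer matrix: bounds and computations. \emph{Math. Program.} 206 (2024), 61--89.

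\bibitem{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff. Fractional Sylvester--Gallai theorems. \emph{Proc. Natl. Acad. Sci. USA} 110 (2013), 19213--19219.

\bibitem{Barthe} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134 (1998), 335--361.

\bibitem{Beck} J.~Beck. On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry. \emph{Combinatorica} 3 (1983), 281--297.

\bibitem{DEPRS} D.~Dadush, F.~Eisenbrand, R.~Pinchasi, T.~Rothvoss and N.~Singer. Excluding a line minor via design matrices and column number bounds for the circuit imbalance measure. \emph{Proc. SODA 2026}, 871--879.

\bibitem{DSW} Z.~Dvir, S.~Saraf and A.~Wigderson. Breaking the quadratic barrier for 3-LCC's over the reals. \emph{Proc. STOC 2014}, 784--793.

\bibitem{Edmonds} J.~Edmonds. Minimum partition of a matroid into independent subsets. \emph{J. Res. Nat. Bur. Standards} 69B (1965), 67--72.

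\bibitem{ENV} F.~Ekbatani, B.~Natura and L.~V\'egh. Circuit imbalance measures and linear programming. In \emph{Surveys in Combinatorics 2022}, Cambridge University Press, 2022.

\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65 (2002), 612--625.

\bibitem{Fujishige} S.~Fujishige. Theory of principal partitions revisited. In \emph{Research Trends in Combinatorial Optimization}, Springer, 2009.

\bibitem{GNW} J.~Geelen, P.~Nelson and Z.~Walsh. Excluding a line from complex-representable matroids. \emph{Mem. Amer. Math. Soc.}, 2024.

\bibitem{Heller} I.~Heller. On linear systems with integral valued solutions. \emph{Pacific J. Math.} 7 (1957), 1351--1364.

\bibitem{KL} M.~E.~Kroeker and B.~Lund. Ordinary lines, point degrees, and matroid density. arXiv:2610.21415, 2026.

\bibitem{Kung} J.~P.~S.~Kung. Extremal matroid theory. In \emph{Graph Structure Theory}, Contemp. Math. 147, AMS, 1993, 21--61.

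\bibitem{LPSX} J.~Lee, J.~Paat, I.~Stallknecht and L.~Xu. Polynomial upper bounds on the number of differing columns of $\Delta$-modular integer programs. \emph{Math. Oper. Res.} 48 (2023), 2267--2286.

\bibitem{PSWX} J.~Paat, I.~Stallknecht, Z.~Walsh and L.~Xu. On the column number and forbidden submatrices for $\Delta$-modular matrices. \emph{SIAM J. Discrete Math.} 38 (2024), 1--18.

\bibitem{PGTM} E.~Pribytkova, D.~Gribanov, D.~Taletskii and S.~Moiseev. On the column number of Delta-modular matrices: an $O(m^2\Delta)$ bound via the shifted Heller constant. arXiv:2608.06215, 2026.

\bibitem{ST} E.~Szemer\'edi and W.~T.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3 (1983), 381--392.
\end{thebibliography}

\end{document}
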